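\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\ip}[2]{\left\langle #1\,,\,#2\right\rangle}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bn}{\mathbb{N}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tr}{\operatorname{tr}}
\def\H{\mathcal{H}}
\def\O{\mathcal{O}}
\def\K{\mathcal{K}}
\def\X{\mathcal{X}}
\def\U{\mathcal{U}}

\begin{document}

\title[Cuntz algebras and Kakutani's dichotomy]{Irreducible representations of the Cuntz algebra, Kakutani measures and eigenvalue groups}
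\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kakutani's dichotomy to arbitrary irreducible representations of the Cuntz algebra $\O_N$, and of any separable nuclear $C^*$-algebra. Every $\sigma$-compact set of pure states has a continuous map into product measures under which equivalent states go to equivalent measures and inequivalent states go to singular measures. Hence product measures, or nonnegative monic representations, classify every measurable family of irreducible or factor representations outside a null set. Applying this to circle actions, we prove that the eigenvalue group of every ergodic nonsingular transformation is an $H_2$-group, which solves a problem going back to Host, M\'ela and Parreau. We also show that each of these groups is the group of quasi-invariance of a measure, and we determine all values of Connes' invariant $T(M)$ for factors with separable predual. The classification by product measures does not extend to the whole pure state space.
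\end{abstract}
\maketitle \tableofcontents

\section{Introduction}

For $N\geq2$, a representation of the Cuntz algebra $\O_N$ \cite{Cun77} consists of $N$ isometries whose ranges split a Hilbert space orthogonally. The algebra is simple and nuclear, but not of type I, so by Glimm's theorem \cite{Gli61} its irreducible representations cannot be labeled by real numbers in a Borel way. Much of the literature therefore treats special families, such as the finitely correlated representations \cite{BJKW00}. Dutkay and Jorgensen \cite{DJ14} introduced the monic representations and showed that the nonnegative ones are classified by a measure class. For Markov measures they obtained in this way a dichotomy like Kakutani's for product measures \cite{Kak48}. We ask how much of the representation theory of $\O_N$ can be reached by invariants of this kind.

Criteria of Kakutani type are known for product states and for quasi-free states \cite{Bur69,PS70}. For general representations, the known results mostly say that classification is hard. Countable structures do not suffice \cite{KLP10,Far09}, and Farah \cite{Far09} showed that the problem contains Kakutani's relation, the equality of sequences modulo $\ell^2$. Lupini \cite{Lup26} proved that the problem is the same for all separable nuclear algebras not of type I. Wang \cite{Wan26} proved that measure classes do not give Borel complete invariants for arbitrary bounded operators.

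Our main result, Theorem \ref{thmain}, is an upper bound which matches Farah's lower bound. Given a $\sigma$-compact set of pure states of a separable nuclear $C^*$-algebra, we find continuous real functions $F_1,F_2,\dots$ such that, on this set,
$$\pi_\varphi\cong\pi_\psi\quad\Longleftrightarrow\quad\sum_i|F_i(\varphi)-F_i(\psi)|^2<\infty.$$
No product structure, stationarity or rate of clustering is assumed. Every probability measure on the pure states is carried by a $\sigma$-compact set. So, from the point of view of measure theory, the irreducible representations of $\O_N$ are exactly as hard to classify as product measures.

The theorem has consequences in ergodic theory. If we multiply the isometries of a monic representation by $z\in\bt$, we get an equivalent representation precisely when $z$ is an eigenvalue of the shift. Eigenvalue groups of ergodic nonsingular transformations can be uncountable \cite{Osi77}. Host, M\'ela and Parreau \cite{HMP91} showed that all groups of the form
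$$\Big\{z\in\bt:\sum_ja_j|1-z^{n_j}|^2<\infty\Big\},\qquad a_j\geq0,$$
called $H_2$-groups, occur as eigenvalue groups. Whether there are any others is listed as an open problem in the survey \cite{DS}. We prove that there are none. It follows that every factor with separable predual has the same invariant $T$ as some infinite tensor product of $2\times2$ matrices.

Here is the plan of the paper. In section 2 we recall the monic representations and attach one to a product measure (Proposition \ref{prkak}). In section 3 we prove the main theorem. Its core is Theorem \ref{thwindow}, a criterion for the equivalence of pure states of a UHF algebra in terms of their restrictions to overlapping finite windows.

In section 4 we compute stabilizers of irreducible representations under compact groups. Theorem \ref{thgroups} identifies the gauge stabilizers for $\O_N$ with the eigenvalue groups, with the $H_2$-groups, and with a class of groups of quasi-invariance. Corollary \ref{corT} treats Connes' invariant.

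In section 5 we show that $\sigma$-compactness cannot be dropped: every Borel invariant with values in product measures is constant on a comeager set of pure states of $\O_N$.

\section{Monic representations and product measures}

For measures, $\mu\sim\nu$ means mutual absolute continuity. The pure states of a separable $C^*$-algebra $A$ form a Polish space $P(A)$ in the weak$^*$ topology. For $\varphi,\psi\in P(A)$, we write $\varphi\sim\psi$ if the GNS representations are unitarily equivalent.

We use Kakutani's theorem \cite{Kak48} in the following form. Let $\lambda=\bigotimes_j\lambda_j$ and $\lambda'=\bigotimes_j\lambda_j'$, where $\lambda_j$ and $\lambda_j'$ are probability measures with the same finite support. Then $\lambda\sim\lambda'$ if $\sum_j\|\sqrt{\lambda_j}-\sqrt{\lambda_j'}\|_2^2<\infty$, and $\lambda\perp\lambda'$ otherwise.

\begin{definition}
The algebra $\O_N$ is generated by isometries $S_0,\dots,S_{N-1}$ with $\sum_iS_iS_i^*=1$. The {\it gauge action} of $\bt$ is given by $\gamma_z(S_i)=zS_i$. Let $\K_N=\{0,\dots,N-1\}^{\bn}$, let $\sigma$ be the left shift, and let $\sigma_I$ put the finite word $I$ in front of a sequence.

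A {\it monic system} \cite{DJ14} consists of a finite measure $\mu$ on $\K_N$ and functions $f_i$, nonzero almost everywhere on $\sigma_i(\K_N)$, with $\mu\circ\sigma_i^{-1}=|f_i|^2\mu$. Its {\it monic representation} acts on $L^2(\mu)$ by $S_if=f_i\,(f\circ\sigma)$. It is {\it nonnegative} if all $f_i\geq0$.
\end{definition}

We need three facts from \cite[section 2]{DJ14}.
\begin{enumerate}
\item Two nonnegative monic representations are equivalent if and only if their measures are equivalent.
\item A monic representation is irreducible if and only if $\sigma$ is ergodic for $\mu$.
\item The systems $(\mu,(f_i))$ and $(\mu,(zf_i))$ give equivalent representations if and only if $h\circ\sigma=zh$ for some measurable $h$ with $|h|=1$.
\end{enumerate}

\begin{definition}\label{defkak}
Let $Z_1,Z_2,\dots$ be pairwise disjoint finite sets of positive integers, and let $\lambda_j$ be a probability measure with support $Z_j$. Put $Z=\prod_jZ_j$, $\lambda=\bigotimes_j\lambda_j$ and $\hat\lambda_j(z)=\sum_n\lambda_j(n)z^n$. Define $c:Z\to\K_N$ and a finite measure on $\K_N$ by
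$$c(k)=0^{k_1-1}1\,0^{k_2-1}1\cdots,\qquad \mu_\lambda=\sum_{I}\sum_{n\geq0}(2N)^{-|I|}2^{-n}\,\lambda\circ(\sigma_I\sigma^nc)^{-1}.$$
Here $I$ runs over all finite words, including the empty one.
\end{definition}

Part (iii) of the next proposition is the classical computation of eigenvalues for product systems; see \cite{Osi77,HMP91}.

\begin{proposition}\label{prkak}
With this notation:
\begin{enumerate}
\item $\mu_\lambda$ defines an irreducible nonnegative monic representation $\rho_\lambda$.
\item For $\lambda,\lambda'$ on the same space $Z$, we have $\rho_\lambda\cong\rho_{\lambda'}$ if and only if $\lambda\sim\lambda'$.
\item $\rho_\lambda\circ\gamma_z\cong\rho_\lambda$ if and only if $\sum_j(1-|\hat\lambda_j(z)|)<\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
The images of $\mu_\lambda$ under $\sigma$ and under $\sigma_i$ are absolutely continuous with respect to $\mu_\lambda$. Since $\sigma_i\sigma$ is the identity on $\sigma_i(\K_N)$, the measure $\mu_\lambda\circ\sigma_i^{-1}$ is equivalent to the restriction of $\mu_\lambda$ to that set. So we have a nonnegative monic system.

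The distance between two consecutive ones in $c(k)$ determines their index, because the $Z_j$ are disjoint. Hence $\sigma^nc(k)=\sigma^mc(k')$ for some $n,m$ exactly when $k$ and $k'$ differ in finitely many places, and then $n-m=\sum_j(k_j-k_j')$. Thus $\sigma$-invariant sets pull back to tail sets, and the zero--one law gives (i).

If $\lambda\sim\lambda'$, then $\mu_\lambda\sim\mu_{\lambda'}$. Otherwise there is a Borel set $E$ with $\lambda(E)=1$ and $\lambda'(E)=0$, which we may saturate to a tail set. The sets $\bigcup_{I,n}\sigma_I\sigma^nc(E)$ and $\bigcup_{I,n}\sigma_I\sigma^nc(Z\setminus E)$ are disjoint and carry $\mu_\lambda$ and $\mu_{\lambda'}$. This proves (ii).

The formula $h(\sigma_I\sigma^nc(k))=z^{n-|I|}u(k)$ matches the unimodular solutions of $h\circ\sigma=zh$ with the measurable functions $u:Z\to\bt$ which satisfy, almost everywhere,
\begin{equation}\label{equ}
u(k')=z^{\sum_j(k_j-k_j')}u(k)\quad\mbox{if $k,k'$ differ in finitely many places.}
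\end{equation}
If the series in (iii) converges, choose $t_j\in\bt$ with $t_j\hat\lambda_j(\bar z)\geq0$. The products $u_n=\prod_{j\leq n}t_jz^{-k_j}$ satisfy $\|u_n-u_m\|_2^2=2-2\prod_{m<j\leq n}|\hat\lambda_j(z)|$, so they converge to a solution of \eqref{equ}. Conversely, a solution has the form $z^{-k_1-\dots-k_n}v_n(k_{n+1},\dots)$ for every $n$. Therefore
$$|\mathbb E(u\mid k_1,\dots,k_m)|\leq\prod_{j>m}|\hat\lambda_j(z)|.$$
The left side tends to $1$ as $m\to\infty$, so the series converges.
\end{proof}

\section{A universal dichotomy}

Our aim in this section is the following theorem.

\begin{theorem}\label{thmain}
Let $A$ be a separable nuclear $C^*$-algebra, for example $\O_N$, and let $\X\subset P(A)$ be $\sigma$-compact. There are continuous functions $F_i:P(A)\to[-1,1]$, $i\in\bn$, such that for $\varphi,\psi\in\X$,
$$\varphi\sim\psi\quad\Longleftrightarrow\quad\sum_i|F_i(\varphi)-F_i(\psi)|^2<\infty.$$
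Consequently, the product measures
$$\kappa_\varphi=\bigotimes_i\Big(\frac12+\frac{F_i(\varphi)}4,\ \frac12-\frac{F_i(\varphi)}4\Big),\qquad(\varphi\in\X),$$
on $\K_2$ satisfy $\kappa_\varphi\sim\kappa_\psi$ if $\varphi\sim\psi$, and $\kappa_\varphi\perp\kappa_\psi$ otherwise.
\end{theorem}

We first pass to a UHF algebra, and group its tensor factors into blocks so long that deleting one block makes the two sides almost independent. Deleting every fourth block then leaves almost a product state, to which Kakutani's argument applies. The main point is that, for a pure state, the deleted blocks can be restored from their neighbors, with an error which is quadratic in the distance between the states.

Several ingredients are known. The passage to a UHF algebra is due to Kirchberg \cite{Kir95}; we include a proof of the version that we need. Coarse graining to a Markov structure occurs, for a single measure, in \cite{DH03}. That independence from the outside allows recovery is a principle of quantum error correction \cite{SW02}, and local recovery maps are patched together in \cite{BK19}.

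\begin{lemma}\label{lemface}
Let $A$ be separable, unital and nuclear. There is an affine homeomorphism $\varphi\mapsto\hat\varphi$ from the state space of $A$ onto a closed face of the state space of a UHF algebra $\fB=\bigotimes_{n\geq1}M_{d_n}$. It maps pure states to pure states, and $\varphi\sim\psi$ if and only if $\hat\varphi\sim\hat\psi$.
\end{lemma}

\begin{proof}
By nuclearity, choose inductively unital completely positive maps $\eta_n:A\to M_{k_n}$ and $\beta_n:M_{k_n}\to A$ such that $\beta_n\eta_n\to\mathrm{id}$ pointwise and
$$\|\beta_{n+1}\theta_n-\beta_n\|\leq2^{-n-1},\quad\mbox{where }\theta_n=\eta_{n+1}\beta_n.$$
Then $\iota_n=\lim_l\beta_l\theta_{l-1}\cdots\theta_n$ exists, $\|\iota_n-\beta_n\|\leq2^{-n}$ and $\iota_{n+1}\theta_n=\iota_n$. The map $\varphi\mapsto(\varphi\iota_n)_n$ is affine and continuous, with values in the sequences of states $(\omega_n)$ such that $\omega_{n+1}\theta_n=\omega_n$. It is injective because $\iota_n\eta_n\to\mathrm{id}$. It is onto: for such a sequence, $\|\omega_{l+1}\eta_{l+1}\iota_n-\omega_n\|\leq2^{-l}$ when $l\geq n$, so any cluster point of $\omega_l\eta_l$ is a preimage.

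Write $\theta_n(y)=v_n^*(y\otimes1)v_n$ with an isometry $v_n:\bc^{k_{n+1}}\to\bc^{k_n}\otimes\bc^{d_{n+1}}$ and $d_{n+1}\geq2$. Put $d_1=k_1$, $w_1=1$ and $w_{n+1}=(w_n\otimes1)v_n$. The formula
$$\hat\varphi(a)=\omega_n(w_n^*aw_n),\quad(a\in M_{d_1}\otimes\dots\otimes M_{d_n}),$$
identifies the sequences $(\omega_n)$ with the states of $\fB$ which take the value $1$ on every projection $w_nw_n^*$. These states form a closed face.

Finally, two distinct pure states are inequivalent exactly when the segment between them is a face of the state space. This property is preserved in both directions.
\end{proof}

For $\Lambda\subset\bn$, let $\fB_\Lambda=\bigotimes_{n\in\Lambda}M_{d_n}$, and let $\varphi_\Lambda$ be the restriction of $\varphi$ to $\fB_\Lambda$. When $\Lambda$ is finite we identify $\varphi_\Lambda$ with its density matrix. We use three standard results.

First, pure states of $\fB$ satisfy Powers' criterion \cite[Theorem 2.7]{Pow67}:
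\begin{equation}\label{eqpowers}
\varphi\sim\psi\quad\Longleftrightarrow\quad\lim_n\|\varphi_{(n,\infty)}-\psi_{(n,\infty)}\|=0.
\end{equation}
Second, density matrices satisfy the inequalities \cite{PS70}
\begin{equation}\label{eqps}
2-2\tr(\sqrt\rho\sqrt{\rho'})=\|\sqrt\rho-\sqrt{\rho'}\|_2^2\leq\|\rho-\rho'\|_1\leq2\|\sqrt\rho-\sqrt{\rho'}\|_2.
\end{equation}
Third, let $\xi\in\H\otimes\H_1$ and $\xi'\in\H\otimes\H_2$ be unit vectors with reduced density matrices $\rho,\rho'$ on $\H$, where $\dim\H_1\leq\dim\H_2<\infty$. By Uhlmann's theorem \cite{Uhl76} and \eqref{eqps}, there is an isometry $V_0:\H_1\to\H_2$ with
\begin{equation}\label{equhl}
\ip{\xi'}{(1\otimes V_0)\xi}=\|\sqrt\rho\sqrt{\rho'}\|_1\geq1-\tfrac12\|\rho-\rho'\|_1.
\end{equation}

\begin{lemma}\label{lemcluster}
\begin{enumerate}
\item Let $\varphi_k\to\varphi$ in $P(\fB)$, and let $a_k\in\fB_{(k,\infty)}$ with $0\leq a_k\leq1$. Then every weak$^*$ cluster point of $\varphi_k(\,\cdot\,a_k)$ is a multiple of $\varphi$.
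\item Let $\X\subset P(\fB)$ be compact, $n\geq0$ and $\varepsilon>0$. There is $m>n$ such that
$$\|\varphi_{[1,n]\cup(m,\infty)}-\varphi_{[1,n]}\otimes\varphi_{(m,\infty)}\|\leq\varepsilon,\quad(\varphi\in\X).$$
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\geq0$ lies in $\fB_{[1,k]}$, then $0\leq\varphi_k(xa_k)\leq\varphi_k(x)$. So a cluster point lies between $0$ and the pure state $\varphi$, which gives (i).

Suppose (ii) fails, and expand in the matrix units of $\fB_{[1,n]}$. We obtain a matrix unit $e$, a number $\varepsilon'>0$, states $\varphi_k\in\X$ and positive contractions $a_k\in\fB_{(k,\infty)}$ with $|\varphi_k(ea_k)-\varphi_k(e)\varphi_k(a_k)|\geq\varepsilon'$. A subsequence of $(\varphi_k)$ converges in $\X$, and this contradicts (i).
\end{proof}

\begin{lemma}\label{lemrec}
Let $\varphi\in P(\fB)$, let $B\subset W$ be finite subsets of $\bn$, and suppose that
$$\|\varphi_{B\cup W^c}-\varphi_B\otimes\varphi_{W^c}\|\leq\varepsilon.$$
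Write $\fB_W=B(\H_W)$. There are a finite dimensional Hilbert space $L$, a unit vector $e\in L$ and an isometry $V:\H_W\to\H_W\otimes L$ with the following properties.
\begin{enumerate}
\item $V^*(a\otimes1)V\in\fB_{W\setminus B}$ for all $a\in\fB_W$.
\item The contraction $y=(1\otimes e^*)V\in\fB_W$ satisfies, for every state $\psi$,
$$1-\operatorname{Re}\psi(y)\leq\varepsilon+4\|\sqrt{\varphi_W}-\sqrt{\psi_W}\|_2^2.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $C=W\setminus B$. The GNS vector $\xi$ of $\varphi$ lies in a space $\H_B\otimes\H_C\otimes\H_R$, and $\fB_{W^c}$ acts irreducibly on $\H_R$ because $\varphi$ is pure. By Kaplansky's density theorem, the reduced density matrices of $\xi$ satisfy $\|\rho_{BR}-\rho_B\otimes\rho_R\|_1\leq\varepsilon$.

Let $\H_{B'}$ and $\H_E$ be copies of $\H_B$. Let $\xi'$ be the copy of $\xi$ in $\H_{B'}\otimes\H_C\otimes\H_R$, and let $e\in L:=\H_B\otimes\H_E$ be a unit vector with reduced density matrix $\rho_B$. On $\H_B\otimes\H_R$, the vector $\xi'\otimes e$ has reduced density matrix $\rho_B\otimes\rho_R$. By \eqref{equhl}, there is an isometry $V_0:\H_C\to\H_{B'}\otimes\H_C\otimes\H_E$ with
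$$\ip{\xi'\otimes e}{(1\otimes V_0)\xi}\geq1-\varepsilon/2.$$
Let $V=1_B\otimes V_0$, and identify the factor $\H_{B'}\otimes\H_C$ of its target with $\H_W$. Then $V^*(a\otimes1)V=1_B\otimes V_0^*(a\otimes1_E)V_0$, which is (i), and $\varphi(y)\geq1-\varepsilon/2$.

The operator $t=1-\operatorname{Re}y$ satisfies $0\leq t\leq2$ and $\varphi(t)\leq\varepsilon/2$. Hence
$$\psi(t)=\|t^{1/2}\sqrt{\psi_W}\|_2^2\leq2\varphi(t)+2\|t\|\,\|\sqrt{\varphi_W}-\sqrt{\psi_W}\|_2^2,$$
which gives (ii).
\end{proof}

\begin{definition}
Given integers $0=b_0<b_1<\cdots$, define the {\it blocks} $B_j=(b_{j-1},b_j]$ and, for $j\geq2$, the {\it windows} $W_j=B_{j-1}\cup B_j\cup B_{j+1}$. A state $\varphi$ of $\fB$ is {\it adapted from $j_0$ on} if
\begin{equation}\label{eqadapt}
\|\varphi_{\bn\setminus B_j}-\varphi_{[1,b_{j-1}]}\otimes\varphi_{(b_j,\infty)}\|\leq4^{-j},\quad(j\geq j_0).
\end{equation}
\end{definition}

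\begin{theorem}\label{thwindow}
Let $\varphi,\psi\in P(\fB)$ be adapted from $j_0\geq2$ on, and put $\delta_j=\|\sqrt{\varphi_{W_j}}-\sqrt{\psi_{W_j}}\|_2$. Then $\varphi\sim\psi$ if and only if $\sum_j\delta_j^2<\infty$. Moreover, for $l\geq j_0$,
\begin{equation}\label{equnif}
\|(\varphi-\psi)_{(b_{l-2},\infty)}\|\leq\tfrac12\quad\Longrightarrow\quad\sum_{j\geq l}\delta_j^2\leq8\log2.
\end{equation}
\end{theorem}

\begin{proof}
For $j\geq j_0$ and $k\geq0$, let $\Lambda(j,k)=W_j\cup W_{j+4}\cup\dots\cup W_{j+4k}$. Consecutive windows in this union are separated by the blocks $B_{j+2},B_{j+6},\dots$. Applying \eqref{eqadapt} at each of these blocks gives
\begin{equation}\label{eqprod}
\Big\|\omega_{\Lambda(j,k)}-\bigotimes_{i=0}^k\omega_{W_{j+4i}}\Big\|\leq4^{-j},\quad(\omega=\varphi,\psi).
\end{equation}

Assume the left side of \eqref{equnif}, and let $j\geq l$. The two product states in \eqref{eqprod} are then at distance at most $1$. By \eqref{eqps}, $\prod_{i=0}^k(1-\delta_{j+4i}^2/2)\geq1/2$ for all $k$, so $\sum_i\delta_{j+4i}^2\leq2\log2$. Adding over $j=l,\dots,l+3$ proves \eqref{equnif}. By \eqref{eqpowers}, the series converges whenever $\varphi\sim\psi$.

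For the converse, assume $\sum_j\delta_j^2<\infty$. From \eqref{eqprod} and \eqref{eqps},
\begin{equation}\label{eqkept}
\|(\varphi-\psi)_{\Lambda(j,k)}\|\leq2\cdot4^{-j}+2\Big(\sum_{i\geq j}\delta_i^2\Big)^{1/2}=:p_j.
\end{equation}
It remains to restore the deleted blocks.

Let $i>j_0$, and let $J_-$ and $J_+$ be the parts of $W_i^c$ to the left and to the right of $W_i$. By \eqref{eqadapt} at $i-1$ and $i+1$, the state $\varphi_{B_i\cup W_i^c}$ is within $5\cdot4^{-i}$ of $\varphi_{J_-}\otimes\varphi_{B_i}\otimes\varphi_{J_+}$. By restriction, $\varphi_{W_i^c}$ is within the same distance of $\varphi_{J_-}\otimes\varphi_{J_+}$. So Lemma \ref{lemrec} applies to $\varphi$ and $B_i\subset W_i$ with $\varepsilon=10\cdot4^{-i}$. It gives $V_i,e_i,y_i$ with
$$1-\operatorname{Re}\omega(y_i)\leq10\cdot4^{-i}+4\delta_i^2,\quad(\omega=\varphi,\psi).$$

Fix $j\geq j_0$ and $k\geq1$, and let $i$ run over $j+2,j+6,\dots,j+4k-2$. These windows $W_i$ are disjoint and lie in the interval $J=(b_{j-2},b_{j+4k+1}]$. Let $V,e,y$ be the tensor products of the $V_i,e_i,y_i$, with the identity on the rest of $J$. By Lemma \ref{lemrec}(i), the contraction $\Phi(a)=V^*(a\otimes1)V$ maps $\fB_J$ into $\fB_{\Lambda(j,k)}$. By \eqref{eqprod} for $\Lambda(j+2,k-1)$,
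$$|\omega(y)|\geq\prod_i|\omega(y_i)|-4^{-j}\geq1-q_j,\qquad q_j:=4^{-j}+\sum_{i\geq j}(10\cdot4^{-i}+4\delta_i^2).$$
Let $\zeta$ be a purification of $\omega_J$. The unit vectors $V\zeta$ and $\zeta\otimes e$ define the states $\omega\circ\Phi$ and $\omega_J$ on $\fB_J$, and their inner product has modulus $|\omega(y)|$. Hence
$$\|\omega\circ\Phi-\omega_J\|\leq2\sqrt{1-|\omega(y)|^2}\leq2\sqrt{2q_j},\quad(\omega=\varphi,\psi).$$
The same map $\Phi$ serves for both states, so \eqref{eqkept} gives
$$\|\varphi_J-\psi_J\|\leq4\sqrt{2q_j}+p_j.$$
Let $k\to\infty$ and then $j\to\infty$. By \eqref{eqpowers}, $\varphi\sim\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
We may adjoin a unit to $A$. Write $\X$ as an increasing union of compact sets $\X_j$, and transfer them to $\fB$ by Lemma \ref{lemface}. By Lemma \ref{lemcluster}(ii), choose $b_1,b_2,\dots$ successively so that the $j$-th inequality in \eqref{eqadapt} holds for all $\hat\varphi$ with $\varphi\in\X_j$. Then $\hat\varphi$ is adapted from $j$ on whenever $\varphi\in\X_j$.

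Let $F_i(\varphi)$ list the real and imaginary parts of the entries of the matrices $\sqrt{\hat\varphi_{W_j}}$, $j\geq2$. These functions are continuous and bounded by $1$, and $\sum_i|F_i(\varphi)-F_i(\psi)|^2=\sum_j\delta_j^2$. Theorem \ref{thwindow} gives the first assertion, and Kakutani's theorem gives the second.
\end{proof}

\begin{corollary}\label{cormonic}
In the setting of Theorem \ref{thmain}, one can attach to each $\varphi\in\X$ an irreducible nonnegative monic representation $\rho_{\lambda(\varphi)}$ of $\O_N$, with $\lambda(\varphi)$ continuous in $\varphi$, so that $\varphi\sim\psi$ if and only if $\rho_{\lambda(\varphi)}\cong\rho_{\lambda(\psi)}$.
\end{corollary}

\begin{proof}
Regard $\kappa_\varphi$ as a measure on $\prod_j\{2j-1,2j\}$ and use Proposition \ref{prkak}.
\end{proof}

The purification of states \cite{Wor72} extends the result to factor representations of all types. Recall that for irreducible representations, quasi-equivalence is unitary equivalence.

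\begin{corollary}\label{corae}
Let $(\pi_t)$ be a measurable field of factor representations of a separable nuclear $C^*$-algebra $A$, over a standard $\sigma$-finite measure space. There is a measurable family of product measures $\kappa_t$ on $\K_2$ such that, for all $s,t$ outside one null set, $\kappa_s\sim\kappa_t$ if $\pi_s$ and $\pi_t$ are quasi-equivalent, and $\kappa_s\perp\kappa_t$ otherwise.
\end{corollary}

\begin{proof}
Assume $A$ is unital. A convex combination, with positive weights, of the vector states of a measurable orthonormal basis gives states $\varphi_t$ which are faithful on $\pi_t(A)''$. In the GNS space of $\varphi_t$, let $\xi$ be the cyclic vector and let $J,\Delta$ be the modular data. The representation $a\otimes b^{\rm op}\mapsto aJb^*J$ of the nuclear algebra $A\otimes A^{\rm op}$ is irreducible, because $\pi_t$ is a factor representation. Let $\tilde\varphi_t$ be its vector state at $\xi$. Then $\tilde\varphi_s\sim\tilde\varphi_t$ if and only if $\pi_s$ and $\pi_t$ are quasi-equivalent. One direction follows by restriction to $A\otimes1$, and the other from the uniqueness of the standard form.

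By the spectral theorem, $\tilde\varphi_t(a^*\otimes a^{\rm op})=\ip{a\xi}{\Delta^{1/2}a\xi}$ equals
$$\frac1\pi\int_0^\infty\inf_{x\in A}\big\{r\,\varphi_t((a-x)^*(a-x))+\varphi_t(xx^*)\big\}\,r^{-3/2}\,dr.$$
By polarization, $t\mapsto\tilde\varphi_t$ is measurable. Finite measures on the Polish space $P(A\otimes A^{\rm op})$ are tight, so almost all $\tilde\varphi_t$ lie in one $\sigma$-compact set. Apply Theorem \ref{thmain}.
\end{proof}

\begin{remark}
If $A$ is not of type I, equality modulo $\ell^2$ on the compact space $[0,1]^{\bn}$ reduces continuously to the equivalence of pure states of $A$ \cite{Far09}. So no simpler relation can replace Kakutani's in Theorem \ref{thmain}. The results of this section apply in particular to the unitary duals of second countable, locally compact, amenable groups.
\end{remark}

\section{Classes of stabilizers}

\subsection{Compact groups}

An orbit of a compact group in $P(A)$ is compact, so Theorem \ref{thmain} applies to it. We now average the resulting criterion over the group.

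\begin{theorem}\label{thstab}
Let $\alpha$ be a continuous action of a compact metrizable group $G$ on a separable nuclear $C^*$-algebra $A$. Let $\pi$ be an irreducible representation, and put $G_\pi=\{g:\pi\circ\alpha_g\cong\pi\}$. There are functions $f_i\in C(G)$ such that
$$G_\pi=\Big\{g\in G:\sum_i\int_G|f_i(gh)-f_i(h)|^2\,dh<\infty\Big\}.$$
If $G$ is abelian, there are characters $\chi_j$ and numbers $a_j\geq0$ such that
$$G_\pi=\Big\{g\in G:\sum_ja_j|1-\chi_j(g)|^2<\infty\Big\}.$$
\end{theorem}

\begin{proof}
Assume $A$ is unital, and let $\varphi$ be the state of a unit vector $\xi$ in the space of $\pi$. Carry out the proof of Theorem \ref{thmain} with every $\X_j$ equal to $\{\varphi\alpha_h:h\in G\}$, and put $f_i(h)=F_i(\varphi\alpha_h)$. If $g\notin G_\pi$, then $\varphi\alpha_{gh}\not\sim\varphi\alpha_h$, so $\sum_i|f_i(gh)-f_i(h)|^2=\infty$ for every $h$.

Let $g\in G_\pi$. We show that the same sum is bounded in $h$. The state $\psi=\varphi\alpha_g$ comes from a unit vector $\eta$ in the space of $\pi$. We may assume that $\xi$ and $\eta$ are linearly independent, since otherwise $\psi=\varphi$. By \eqref{equnif}, and since $\delta_j^2\leq2$, it is enough to find $n$ such that
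$$\|(\widehat{\varphi\alpha_h}-\widehat{\psi\alpha_h})_{(n,\infty)}\|\leq\tfrac12,\quad(h\in G).$$
If there is none, there are $h_k\to h$ and positive contractions $a_k\in\fB_{(k,\infty)}$ with $|\widehat{\varphi\alpha_{h_k}}(a_k)-\widehat{\psi\alpha_{h_k}}(a_k)|\geq1/4$.

Let $\omega_\pm$ be the vector functionals of $(\xi\pm\eta)/\sqrt2$. They are multiples of pure states, and $\varphi+\psi=\omega_++\omega_-$. Compose this identity with $\alpha_{h_k}$, transfer it to $\fB$, and evaluate it at $xa_k$ for $x\in\fB$. Passing to a subsequence and using Lemma \ref{lemcluster}(i) on each term, we obtain nonnegative numbers $s,t,r_\pm$ with
$$s\varphi+t\psi=r_+\omega_++r_-\omega_-,\qquad|s-t|\geq\tfrac14.$$
Since $\pi$ is irreducible, the corresponding rank one operators satisfy the same identity. Comparing coefficients in the basis $\xi,\eta$ gives $s=t=(r_++r_-)/2$, a contradiction.

The last assertion follows from Parseval's formula.
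\end{proof}

\begin{remark}
Nuclearity is needed. Following \cite{Lup26}, let $\Gamma=SL_3(\bz)$ lie densely in a profinite group $G$, and let $A=C(G)\rtimes\Gamma$. The group $G$ acts on $A$ by right translations, and the representation on $\ell^2(\Gamma)$ has stabilizer $\Gamma$. A series as in Theorem \ref{thstab} which is finite on $\Gamma$ is conditionally negative definite there, hence bounded on $\Gamma$ by property (T). By lower semicontinuity it is then finite on all of $G$.
\end{remark}

\subsection{Eigenvalue groups}

Three kinds of subgroups of the circle are compared in \cite{AN87,HMP91}; see also \cite{DS}. We recall them.

\begin{definition}
Let $T$ be an invertible nonsingular transformation of a standard measure space. Its {\it eigenvalue group} $e(T)$ consists of the $z\in\bt$ such that $h\circ T=zh$ for some measurable $h$ with $|h|=1$.

For a finite measure $\mu$ on $\bt$, the {\it group of quasi-invariance} $H(\mu)$ consists of the $z$ such that the rotation of $\mu$ by $z$ is equivalent to $\mu$.

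An {\it $H_2$-group} is a group of the form
\begin{equation}\label{eqH2}
\Big\{z\in\bt:\sum_{j\geq1}a_j|1-z^{n_j}|^2<\infty\Big\},
\end{equation}
where $a_j\geq0$ and the $n_j$ are positive integers, with repetitions allowed.
\end{definition}

\begin{theorem}\label{thgroups}
Fix $N\geq2$. For a subgroup $H$ of $\bt$, the following are equivalent.
\begin{enumerate}
\item $H=\{z:\pi\circ\gamma_z\cong\pi\}$ for an irreducible representation $\pi$ of $\O_N$.
\item The same holds with $\pi$ nonnegative monic.
\item $H=e(T)$ for an ergodic nonsingular transformation $T$.
\item $H=H(\mu)$, where $\mu$ is a finite sum of measures, each quasi-invariant under $H$ and ergodic under a countable subgroup of $H$.
\item $H$ is an $H_2$-group.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (ii) implies (i), and (i) implies (v) by Theorem \ref{thstab}.

Assume (iii). We may take $T$ to be a homeomorphism of a compact metric space $X$ with an ergodic quasi-invariant measure $m$. The nuclear algebra $C(X)\rtimes\bz$ acts irreducibly on $L^2(m)$, by multiplication operators and the Koopman unitary. A unitary which intertwines this representation with its twist by the dual action at $z$ commutes with $C(X)$. So it is a multiplication operator, by an eigenfunction for $z$ or $\bar z$ according to conventions, and conversely such eigenfunctions intertwine. Thus the stabilizer is $e(T)$, and Theorem \ref{thstab} gives (v).

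Assume (iv), and let $\mu_i$ be a summand, ergodic under the countable group $D$. The nuclear algebra $C(\bt)\rtimes D$ acts irreducibly on $L^2(\mu_i)$. The circle acts on this algebra by rotating $C(\bt)$ and fixing the unitaries from $D$, and the stabilizer is $H(\mu_i)$. So $H=\bigcap_iH(\mu_i)$ is a finite intersection of $H_2$-groups, and (v) holds.

Now assume (v). After splitting terms and adding a summable sequence of weights, we may suppose that $0<a_j\leq1/2$ for all $j$. Choose $l_j\geq1$ so that the sets $Z_j=\{l_j,l_j+n_j\}$ are disjoint, and let $\lambda_j$ give these two points the masses $1-a_j$ and $a_j$. Then
$$1-|\hat\lambda_j(z)|^2=a_j(1-a_j)|1-z^{n_j}|^2,$$
and Proposition \ref{prkak} gives (ii).

Statement (iii), which is known from \cite{HMP91}, comes from the same data. Consider the algebra of functions $f\in L^\infty(Z\times\bz)$ with $f(k,m)=f(k',m')$ whenever $k,k'$ differ in finitely many places and $m-m'=\sum_j(k_j-k'_j)$. Translation of $m$ is an ergodic automorphism of this algebra, by the zero--one law. Its unimodular eigenfunctions are the functions $z^mu(k)$ with $u$ as in \eqref{equ}. A point realization $T$ therefore has $e(T)=H$.

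Finally, (iv) follows from Proposition \ref{prquasi} below.
\end{proof}

Measures $\mu$ with $H(\mu)=e(T)$ were found for special transformations in \cite{AN87}, as Riesz products. We also use infinite products. Their factors are made almost independent by the same choice of long blocks as in section 3.

\begin{proposition}\label{prquasi}
Every $H_2$-group $H$ equals $H(\mu)$, where $\mu$ is a sum of at most four measures, each quasi-invariant under $H$ and ergodic under one countable subgroup $D\subset H$.
\end{proposition}

\begin{proof}
If $H$ is finite, take its Haar measure. So let $H$ be dense and given by \eqref{eqH2}. Let $ds$ be normalized Haar measure on $\bt$. Put $f^z(s)=f(zs)$, and define $\nu^z$ for measures so that $(f\,ds)^z=f^z\,ds$.

We shall choose integers $0=r_0<r_1<\cdots$. Put
$$\ell_k(z)=\sum_{r_{k-1}<j\leq r_k}a_j|1-z^{n_j}|^2.$$
The Fourier coefficients of $e^{-\ell_k}$ are nonnegative, even and rapidly decreasing. Their square roots are the Fourier coefficients of a real continuous function $Q_k$, with $\|Q_k\|_2=1$ and $\|Q_k^z-Q_k\|_2^2=2(1-e^{-\ell_k(z)})$. Let $f_{k,\pm}$ be the function $1+\max(\pm Q_k,0)$ divided by its $L^2$ norm, which lies in $[1,2]$. Then
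\begin{equation}\label{eqfk}
\tfrac14(1-e^{-\ell_k(z)})\leq\sum_\pm\|f_{k,\pm}^z-f_{k,\pm}\|_2^2\leq2\ell_k(z).
\end{equation}
For either choice of sign, which we omit from the notation, and for $l\leq k$ of equal parity, put
$$R_{l,k}=f_lf_{l+2}\cdots f_k,\qquad c_k(z)=\int f_kf_k^z\,ds=1-\tfrac12\|f_k^z-f_k\|_2^2.$$

Take $r_1=1$ and $C_0=1$, and suppose $r_1,\dots,r_k$ are chosen. Let $\U_k\subset C(\bt)$ be the compact set of all functions $s^mR_{l,k}R_{l,k}^z$, with $|m|\leq k$, $z\in\bt$, either sign and any $l$. Let $C_k\geq C_{k-1}$ bound their uniform norms, and put $\varepsilon_k=10^{-k-1}C_k^{-2}$. Since $H$ is dense, there is a probability measure $p_k$ carried by a finite symmetric set $D_k\subset H$, containing the earlier sets $D_i$, such that $\|\sum_hp_k(h)u^h-\int u\,ds\|_\infty\leq\varepsilon_k$ for $u\in\U_k$. Therefore every finite positive measure $\nu$ satisfies
\begin{equation}\label{eqavg}
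\Big|\int u\,d\nu-\nu(\bt)\int u\,ds\Big|\leq\varepsilon_k\nu(\bt)+C_k\max_{h\in D_k}\|\nu^h-\nu\|,\quad(u\in\U_k).
\end{equation}
Choose $r_{k+1}>r_k$ with $\sum_{j>r_{k+1}}a_j|1-h^{n_j}|^2\leq(\varepsilon_k/(3C_k))^2$ for $h\in D_k$. This completes the induction. Let $D$ be the group generated by the sets $D_k$.

Fix a sign, and apply \eqref{eqavg} to $\nu=f_{k+2}f_{k+2}^z\,ds$. By \eqref{eqfk}, $\|\nu^h-\nu\|\leq2\|f_{k+2}^h-f_{k+2}\|_2\leq\varepsilon_k/C_k$ for $h\in D_k$. So, for $|m|\leq k$,
\begin{equation}\label{eqrec}
\Big|\int s^mR_{l,k+2}R_{l,k+2}^z\,ds-c_{k+2}(z)\int s^mR_{l,k}R_{l,k}^z\,ds\Big|\leq2\varepsilon_k.
\end{equation}
In particular $\int R_{l,k}R_{l,k}^z\,ds$ is within $3\varepsilon_l$ of $c_l(z)c_{l+2}(z)\cdots c_k(z)$. Taking $z=1$ in \eqref{eqrec}, we see that $R_{l,k}^2\,ds$ converges weakly, as $k\to\infty$, to a measure $\mu_l$ with mass within $3\varepsilon_l$ of $1$. We have $\mu_l=R_{l,k}^2\,\mu_{k+2}$, so $\mu_l\sim\mu_{k+2}$. The Cauchy--Schwarz inequality and \eqref{eqfk} give
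\begin{equation}\label{eqtv}
\|\mu_l^z-\mu_l\|\leq3\liminf_k\|R_{l,k}^z-R_{l,k}\|_2\leq3\Big(12\varepsilon_l+2\sum_{i\geq l}\ell_i(z)\Big)^{1/2}.
\end{equation}
By the choice of $\varepsilon_k$ and $r_{k+1}$, it follows that
\begin{equation}\label{eqsmall}
\lim_kC_k\max_{h\in D_k}\|\mu_{k+2}^h-\mu_{k+2}\|=0.
\end{equation}

For $h\in\bigcup_kD_k$, \eqref{eqsmall} shows that $\mu_l^h$ is the norm limit of the measures $(R_{l,k}^h)^2\mu_{k+2}\ll\mu_l$. So $\mu_l$ is quasi-invariant under $D$. If $E$ is a $D$-invariant Borel set, then \eqref{eqavg} and \eqref{eqsmall} give
\begin{equation}\label{eqerg}
\lim_k\ \sup_{u\in\U_k}\Big|\int_Eu\,d\mu_{k+2}-\mu_{k+2}(E)\int u\,ds\Big|=0.
\end{equation}
With $u=s^mR_{l,k}^2$, this shows that the Fourier coefficients of $\mu_l|_E$ are proportional to those of $\mu_l$. Hence $\mu_l$ is $D$-ergodic.

Two $D$-quasi-invariant ergodic measures are either equivalent or singular. If $z\in H$, then $\|\mu_{k+2}^z-\mu_{k+2}\|\to0$ by \eqref{eqtv}. So $\mu_l^z$ is not singular to $\mu_l$, and $H\subset H(\mu_l)$.

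If $z\notin H$, then by \eqref{eqfk} we can choose the sign and $l\in\{1,2\}$ so that $\sum_i(1-c_{l+2i}(z))=\infty$. By \eqref{eqrec}, $\int R_{l,k}R_{l,k}^z\,ds\to0$. Put $v_k=R_{l,k}^z/R_{l,k}$. Then \eqref{eqerg} with $E=\bt$ gives $\int v_k\,d\mu_l\to0$, and the same argument for $\bar z$ gives $\int v_k^{-1}\,d\mu_l^z\to0$. Thus $\mu_l\{v_k\geq1\}\to0$ and $\mu_l^z\{v_k<1\}\to0$, so $\mu_l\perp\mu_l^z$.

We have four measures whose groups of quasi-invariance intersect in $H$. Keep one measure for each distinct group, and let $\mu$ be the sum. If $z\in H(\mu)$, then by ergodicity the rotation of a summand by $z$ is equivalent to a summand. Rotation does not change the group of quasi-invariance, so it is the same summand. Therefore $H(\mu)=H$.
\end{proof}

\subsection{Connes' invariant $T$}

For a factor $M$, the group $T(M)$ consists of the $t\in\br$ for which the modular automorphism at time $t$ is inner. Connes \cite{Con73} computed it for an infinite tensor product with density matrices $\rho_j$: it is the set of $t$ with $\sum_j(1-|\tr\rho_j^{1+it}|)<\infty$. When $\rho_j$ is proportional to $\operatorname{diag}(1,e^{-x_j})$, with $x_j>0$, this set is
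\begin{equation}\label{eqT}
\Big\{t\in\br:\sum_je^{-x_j}|1-e^{itx_j}|^2<\infty\Big\}.
\end{equation}
These examples turn out to exhaust all possibilities.

\begin{corollary}\label{corT}
A subgroup of $\br$ equals $T(M)$ for some factor $M$ with separable predual if and only if it has the form \eqref{eqT}.
\end{corollary}

\begin{proof}
Only the direct implication needs proof. The group $\{0\}$ is obtained by letting $x_j$ alternate between $1$ and $\sqrt2$, and the infinite cyclic groups by taking $x_j$ constant. Suppose $T(M)$ is none of these, and choose $c>0$ with $2\pi/c\in T(M)$.

The group $T(M)$ is the eigenvalue group of the flow of weights, which is an ergodic nonsingular flow \cite{CT77}. An eigenfunction for $2\pi/c$ maps this flow equivariantly to $\br/c\bz$. So the flow is built under the constant function $c$ over an ergodic transformation $S$, and $T(M)=\{t:e^{ict}\in e(S)\}$.

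By Theorem \ref{thgroups}, $e(S)=\{z:\sum_{n\geq1}a_n|1-z^n|^2<\infty\}$. Here we have collected the terms with equal exponents, and each $a_n$ is finite because $e(S)$ is infinite. Let the value $cn$ occur $\lfloor a_ne^{cn}\rfloor+1$ times in the sequence $(x_j)$. Its total weight in \eqref{eqT} differs from $a_n$ by at most $e^{-cn}$, so \eqref{eqT} equals $T(M)$.
\end{proof}

\section{Generic representations}

The functions in Theorem \ref{thmain} depend on the set $\X$. We show that no single choice works for all pure states. The proof is a category argument of the kind used in the theory of turbulence \cite{Hjo00,KLP10}, with a bound on the number of steps.

\begin{theorem}\label{thgen}
Let $\varphi\mapsto\kappa_\varphi$ be a Borel map from $P(\O_N)$ to the product measures on $\K_2$, such that $\varphi\sim\psi$ implies $\kappa_\varphi\sim\kappa_\psi$. Then the class of $\kappa_\varphi$ is constant on a comeager set. In particular, it is not a complete invariant.
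\end{theorem}

\begin{proof}
The unitary group $U$ of $\O_N$ acts continuously on $P=P(\O_N)$, and its orbits are the equivalence classes. They are dense, so an invariant Borel set is meager or comeager. In particular, the supports of the marginals of $\kappa_\varphi$ are constant on a comeager set. Let $F(\varphi)\in\br^{\bn}$ list the square roots of the marginal probabilities. Then $\|F(u\varphi)-F(\varphi)\|_2<\infty$ for all $u$ and $\varphi$. By Kakutani's theorem, it suffices to show that $F$ is constant modulo $\ell^2$ on a nonmeager set.

By Baire's theorem, there is $k$ such that $\|F(u\varphi)-F(\varphi)\|_2\leq k$ on a comeager part of some open rectangle in $U\times P$. Fix a generic first coordinate $u_1$ in this rectangle, and substitute $w=uu_1^*$ and $\psi=u_1\varphi$. We obtain $\delta>0$, a nonempty open set $V\subset P$ and a meager set $\mathcal N\subset U\times P$ such that
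\begin{equation}\label{eqstep}
\|F(w\psi)-F(\psi)\|_2\leq2k\quad\mbox{if }\|w-1\|<\delta,\ \psi\in V,\ (w,\psi)\notin\mathcal N.
\end{equation}
We may assume that $V$ is the intersection of $P$ with a convex open set. Let $C$ be a comeager set on which $F$ is continuous, and fix an integer $m>\pi/\delta$. By the Kuratowski--Ulam theorem, there is $\psi\in V$ with the following property: for comeager many $(w_1,\dots,w_m)\in U^m$, no pair $(w_i,w_{i-1}\cdots w_1\psi)$ is in $\mathcal N$, and $w_m\cdots w_1\psi\in C$.

Let $\xi$ be the GNS vector of $\psi$, let $V'\subset V$ be open, and let $\chi\in V'$. The representation is faithful and its image contains no nonzero compact operator. By Glimm's lemma \cite[Lemma 1.4.11]{BO08}, there are unit vectors $\eta_n\perp\xi$, tending weakly to $0$, whose states tend to $\chi$. The states $\psi_i$ of the vectors
$$\cos\Big(\frac{i\pi}{2m}\Big)\xi+\sin\Big(\frac{i\pi}{2m}\Big)\eta_n,\quad(0\leq i\leq m),$$
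tend to convex combinations of $\psi$ and $\chi$. So, for large $n$, they all lie in $V$, and $\psi_m\in V'$. By Kadison's transitivity theorem, there is $w\in U$ with $\|w-1\|<\delta$ and $w^i\psi=\psi_i$ for all $i$.

Perturb $(w,\dots,w)$ to a generic $m$-tuple and apply \eqref{eqstep} $m$ times. We find $\chi'\in V'\cap C$ with $\|F(\chi')-F(\psi)\|_2\leq2km$. Such states $\chi'$ are therefore dense in $V$. By continuity on $C$ and Fatou's lemma, the same bound holds on all of $V\cap C$, as required.

Finally, each equivalence class is a countable union of closed norm balls of radius $1$ in $P$. These balls are weak$^*$ closed, and Glimm's lemma shows that they have empty interior. So every class is meager.
\end{proof}

\begin{remark}
Theorems \ref{thmain} and \ref{thgen} determine how far product measures can go. We do not know whether a single Borel map into arbitrary measure classes can classify all irreducible representations of $\O_N$. By Corollary \ref{corae}, such a classification exists almost everywhere for every measure on $P(\O_N)$.
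\end{remark}

\end{document}
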